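\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Law}{Law}

\begin{document}

\title{\Large\bf Exponential Mixing of White-Forced Navier-Stokes Flows\\
in Pipes and Other Unbounded Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
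\maketitle

\begin{abstract}
A controllability criterion for exponential mixing is proved for the two-dimensional Navier-Stokes equations with white noise on any domain where the linear part is coercive. It is applied to noise acting on finitely many modes and, in the pipe and the plane, to noise confined to an arbitrarily thin band of wave numbers. In the infinite pipe with no-slip walls, we obtain exponential mixing of infinite-energy solutions for every flux in the energy stability range of Poiseuille flow.
\end{abstract}

{\bf Key words.} Stochastic Navier-Stokes equations, exponential mixing, pipe flow, degenerate noise, tail estimates.

{\bf MSC 2020.} Primary 37L55. Secondary 60H15, 35Q30, 37A25.

\section{Introduction}

This paper concerns the long-time statistics of the stochastic Navier-Stokes equations on an unbounded open set $D\subseteq\R^2$:
\be\label{intro1}
du+\big(-\nu\Delta u+au+(u\cdot\nabla)u+\nabla p\big)dt=f\,dt+\sigma\,dW,
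\qquad \dv u=0,\qquad u|_{\partial D}=0 .
\ee
Here $\nu>0$ is the viscosity, $a\ge0$ is a friction coefficient, $f$ is a given force, $W$ is a cylindrical Wiener process, and $\sigma$ is a Hilbert-Schmidt operator. Our main example is the pipe $D=\R\times(-1,1)$ with $a=0$ and a prescribed flux.

The equation is called mixing if the law of every solution converges to one and the same invariant measure. On bounded domains, mixing is well understood when the noise acts on sufficiently many modes, their number depending on $\nu$; see \cite{bkl,ems,fm,ks12}. On the torus, Hairer and Mattingly \cite{hm06,hm08} proved exponential mixing with a set of forced modes that does not depend on $\nu$. These works use the compactness of Sobolev embeddings.

On unbounded domains, invariant measures were constructed by Brze\'zniak and Li \cite{bl}. Kuksin and Shirikyan \cite[Open Problems 1 and 2]{ks17} asked for uniqueness and mixing in the pipe and in the plane. Nersesyan \cite{ner} proved exponential mixing in Poincar\'e domains for bounded non-degenerate noise. For white noise, Nersesyan and Zhao obtained an exponential rate for the Ginzburg-Landau equation \cite{nz1} and a polynomial rate for \eqref{intro1} in the plane \cite{nz2}. The closest result is that of Zhao \cite{zhao}, who proved polynomial mixing in the pipe with zero flux, including infinite-energy solutions. His finite-energy argument extends to all Poincar\'e domains, and he left non-zero flux open. In both \cite{nz2} and \cite{zhao}, the noise must act on a number of modes that depends on $\nu$.

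We show that the rate is exponential, that the forced directions can be chosen independently of $\nu$, and that the flux need not vanish. All of this follows from one criterion, Theorem \ref{crit}. Its consequences are as follows.
\begin{itemize}
\item In every Poincar\'e domain, noise on sufficiently many modes gives exponential mixing. No regularity of $\partial D$ is needed, and $f$ and $\sigma$ only have to belong to the energy class (Theorem \ref{modes}).
\item In the pipe, it suffices to force an arbitrary nonempty open symmetric set of streamwise wave numbers. The same set works for all $\nu$ and all square integrable $f$. In the plane with $a>0$, any such set of wave vectors suffices, for instance a thin annulus (Theorem \ref{band}). This is a counterpart of the Hairer-Mattingly theorem for continuous spectrum.
\item For either kind of noise, infinite-energy solutions in the pipe mix exponentially in the uniformly local norm, for every flux at which Poiseuille flow is energy stable (Theorem \ref{pipe}).
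\end{itemize}
The last statement answers the pipe problem of \cite{ks17} in that range of fluxes. We do not solve that problem for all fluxes, although we show that the conclusion of Theorem \ref{pipe} is false for large flux.

Our use of tail estimates resembles the method by which Wang \cite{wan09} proved the upper semicontinuity of random attractors on $\R^n$; see also \cite{wan99}. A cut-off separates a bounded region, where the embeddings are compact, from a far field that is uniformly small. A statement uniform in a parameter is then obtained by contradiction along a convergent subsequence. We apply a weak compactness argument to difference quotients of the solution map, with the initial datum as the parameter. The obstacle is that the far field is not small when the initial data range over a ball of $L^2$. What the cut-off does show is that the far field interacts only weakly with any fixed solution. It therefore solves the unforced equation in the limit, and its total dissipation is bounded independently of time (Lemma \ref{tail}). This lets us use the weak compactness of the ball in place of strong compactness. The finite-energy argument needs no weighted estimate and no estimate of the pressure.

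Section 2 collects some facts on Markov semigroups, and Section 3 gives an abstract mixing theorem. The equation is set up in Section 4 and estimated in Section 5. Section 6 proves the criterion and treats finitely many forced modes. Band-limited noise is studied in Section 7, and infinite-energy pipe flow in Section 8.

The symbols $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(D)$, and $\|\cdot\|_p$ to $L^p(D)$. Operator norms are also written $\|\cdot\|$. The positive constants $c$ and $C$ may differ at each occurrence, and $o(1)$ refers to $n\to\infty$.

\section{Mixing Markov semigroups}

In this section and the next, $(H,\|\cdot\|)$ is a separable Hilbert space and $P_t(u,\cdot)$ is a Feller transition function on $H$.

\begin{defn}
For a continuous symmetric function $d\ge0$ on $H\times H$ and probability measures $\mu_1,\mu_2$, let $\T_d(\mu_1,\mu_2)$ be the infimum of $\E\,d(Y_1,Y_2)$ over all pairs with $\Law Y_i=\mu_i$. We write $\T$ when $d(u,v)=\min\{1,\|u-v\|\}$.
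\end{defn}

The metric $\T$ is complete, induces weak convergence, and is equivalent to the dual-Lipschitz metric. For every coupling $\pi$ of $\mu_1$ and $\mu_2$,
\be\label{convex}
\T_d(\mu_1P_t,\mu_2P_t)\le\int\T_d\big(P_t(u,\cdot),P_t(v,\cdot)\big)\,\pi(du,dv).
\ee
These facts can be found in \cite[Chapters 4 and 6]{vil}.

\begin{defn}
The semigroup is exponentially mixing if it has a unique invariant probability measure $\mu$ and
$$\T(P_t(u,\cdot),\mu)\le Ce^{-ct}(1+\|u\|^2)\quad\mbox{for all } u\in H,\ t\ge0.$$
\end{defn}

Put $\|\mu_1-\mu_2\|_{TV}=\sup_G|\mu_1(G)-\mu_2(G)|$, where $G$ ranges over the Borel sets.

\begin{prop}\label{shift}
Let $\omega$ be a standard Gaussian vector in $\R^m$ and let $g\in C_c^\infty(\R^m;\R^{m\times m})$. Then $\|\Law(\omega+g(\omega)y)-\Law\omega\|_{TV}\le C_g|y|$ for all $y\in\R^m$.
\end{prop}

\begin{proof}
Only small $y$ matter. Then $x\mapsto x+g(x)y$ is a diffeomorphism equal to the identity outside a fixed compact set, and its inverse is within $C|y|$ of the identity in $C^1$. The two densities thus agree outside that set and differ by at most $C|y|$ on it.
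\end{proof}

\section{Exponential mixing of non-compact Markov semigroups}

Fix $\eta>0$ and put $\Psi(u)=e^{\eta\|u\|^2}$. We make three assumptions. First, for some $\gamma,C_0>0$,
\be\label{h1}
P_t\Psi(u)\le C_0\exp\big(\eta e^{-\gamma t}\|u\|^2\big),\qquad u\in H,\ t\ge0 .
\ee
Second, there is $u_*\in H$ such that, for all $R,r>0$,
\be\label{h2}
\inf_{\|u\|\le R}P_t\big(u,\{v:\|v-u_*\|<r\}\big)>0\quad\mbox{for all sufficiently large } t.
\ee
Third, there are $T,\delta_0,C_1>0$ and $\alpha\in(0,1]$ with the following property. Whenever $\|u-v\|\le\delta_0$, there are random variables $Y,Y'$ with $\Law Y=P_T(u,\cdot)$ and
\be\label{h3}
\|\Law Y'-P_T(v,\cdot)\|_{TV}\le C_1\|u-v\|,\qquad
\E\big[\|Y-Y'\|^\alpha\Psi(Y)\big]\le\tfrac12\|u-v\|^\alpha\Psi(u).
\ee

\begin{thm}\label{abstract}
Under \eqref{h1}-\eqref{h3}, the semigroup is exponentially mixing.
\end{thm}

\begin{proof}
Let $\delta=\min\{1,\delta_0,1/(4C_1)\}$ and
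$$d(u,v)=\min\big\{1,\ \delta^{-\alpha}\|u-v\|^\alpha\min\{\Psi(u),\Psi(v)\}\big\}.$$
Suppose $d(u,v)<1$ and, by symmetry, $\Psi(u)\le\Psi(v)$. Then $\|u-v\|\le\delta d(u,v)$. Changing $Y'$ on an event of probability at most $C_1\|u-v\|$ gives a variable with law $P_T(v,\cdot)$. Hence
\be\label{contr}
\T_d(P_T(u,\cdot),P_T(v,\cdot))\le\tfrac34d(u,v)\quad\mbox{if } d(u,v)<1.
\ee
Since $d\le1$, it follows from \eqref{convex} that $P_T$ does not increase $\T_d$. So \eqref{contr} also holds for all positive multiples of $T$.

Put $K=C_0^2$. By \eqref{h1}, $P_t\Psi\le C_0\Psi^{1/2}\le\Psi/4+K$ for large $t$. Take $r$ so small that $d\le1/2$ for any two points within distance $r$ of $u_*$. By \eqref{h2} and the independent coupling, there are a large multiple $\tau$ of $T$ and $q_0<1$ such that
$$\T_d(P_\tau(u,\cdot),P_\tau(v,\cdot))\le q_0d(u,v)\quad\mbox{if } d(u,v)<1\ \mbox{ or }\ s:=\Psi(u)+\Psi(v)\le8K .$$
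Choose $\epsilon>0$ with $q_0(1+2\epsilon K)<1$, and let $\tilde d=(d\,(1+\epsilon s))^{1/2}$. The Cauchy-Schwarz inequality gives
$$\T_{\tilde d}(P_\tau(u,\cdot),P_\tau(v,\cdot))^2\le\T_d(P_\tau(u,\cdot),P_\tau(v,\cdot))\,(1+\epsilon s/4+2\epsilon K).$$
In the two cases above, the right side is at most $q_0(1+2\epsilon K)\tilde d^{\,2}$. If $d=1$ and $s>8K$, it is at most $1+\epsilon s/2\le\frac{1+4\epsilon K}{1+8\epsilon K}\tilde d^{\,2}$. Thus $P_\tau$ is a strict contraction for $\T_{\tilde d}$.

We have $\min\{1,\|u-v\|\}\le\tilde d(u,v)\le Cs$. Therefore \eqref{convex} and \eqref{h1} yield
$$\T(P_t(u,\cdot),P_{t+t'}(v,\cdot))\le Ce^{-ct}(\Psi(u)+\Psi(v)),\qquad t,t'\ge0 .$$
By completeness, there is a measure $\mu$, independent of $u$, with $\T(P_t(u,\cdot),\mu)\le Ce^{-ct}\Psi(u)$. It is invariant by the Feller property, and the convergence shows that it is the only invariant measure.

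If $\|u\|^2\le e^{\gamma t/2}$, then $P_{t/2}\Psi(u)\le C_0e^\eta$, and conditioning at time $t/2$ gives $\T(P_t(u,\cdot),\mu)\le Ce^{-ct/2}$. Otherwise $\T(P_t(u,\cdot),\mu)\le1\le e^{-\gamma t/2}\|u\|^2$.
\end{proof}

Theorem \ref{abstract} is a version of the weak Harris theorem of \cite{hms}, with a function $d$ of the type used in \cite{bks}. Couplings obtained by shifting the noise with a stabilizing control go back to \cite{shi,kns}. They were combined with asymptotic compactness in \cite{ner,lwxzz}. In those four papers the noise is bounded, so the problem can be reduced to a compact invariant set. White noise has no such set, and our main task is to verify \eqref{h3} for all $u\in H$.

\section{Stochastic Navier-Stokes equations on unbounded domains}

Let $D\subseteq\R^2$ be any nonempty open set. Let $H$ and $V$ be the closures in $L^2$ and $H^1$ of the divergence-free fields in $C_c^\infty(D;\R^2)$, with $\|u\|_V^2=\|u\|^2+\|\nabla u\|^2$. Fix an orthonormal basis $(e_j)$ of $H$, and let $\Pi_N$ be the orthogonal projection onto $H_N=\mathrm{span}\{e_1,\dots,e_N\}$. Put $\la B(u,v),w\ra=-((u\cdot\nabla)w,v)$. For $u,v\in V$,
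\be\label{bil}
\la B(u,v),v\ra=0,\qquad\|B(u,v)\|_{V'}\le\big\||u||v|\big\|,\qquad
\|u\|_4^2\le\sqrt2\|u\|\|\nabla u\|\le\|u\|_V^2 .
\ee

To allow a flux, we write the velocity as $U+u$, where $U\in W^{1,\infty}(D)$ is a steady solution of the unforced equation. Then \eqref{intro1} becomes
\be\label{ns}
du+(Au+B(u,u))dt=f\,dt+\sigma\,dW,\qquad u(0)=u_0\in H,
\ee
where $\la Au,v\ra=\nu(\nabla u,\nabla v)+a(u,v)+((U\cdot\nabla)u+(u\cdot\nabla)U,v)$. We assume that $f\in V'$, that $W$ is cylindrical on $\ell^2$, and that $\sigma$ belongs to the Hilbert-Schmidt class $HS(\ell^2,H)$. The closure in $H$ of the range of $\sigma$ is denoted by $E_\sigma$. Our standing hypothesis is that, for some $\gamma>0$,
\be\label{coer}
\la Au,u\ra\ge\gamma\|u\|_V^2\quad\mbox{for all } u\in V .
\ee

For $U=0$, this holds for every $\nu>0$ if $D$ satisfies the Poincar\'e inequality or if $a>0$. By {\it the pipe with flux $\Phi$} we mean the case $D=\R\times(-1,1)$, $a=0$, $U=(\frac34\Phi(1-x_2^2),0)$. There \eqref{coer} holds if
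\be\label{flux}
|\Phi|<\nu\,\mathrm{Re}_E,\qquad\mbox{where}\quad
\frac1{\mathrm{Re}_E}=\sup_{0\ne v\in V}\frac{3\,|\int_Dx_2v_1v_2\,dx|}{2\,\|\nabla v\|^2}.
\ee
This is the classical energy stability range of Poiseuille flow.

For $T>0$, let $Q_T=(0,T)\times D$ and
$$\X_T=C([0,T];H)\cap L^2(0,T;V),\qquad\W_T=L^2(0,T;V)\cap H^1(0,T;V').$$
Then $\W_T\subset\X_T\subset L^4(Q_T)$. For $k\in L^2(0,T;V')$, let $Lk\in\W_T$ solve $y'+Ay=k$, $y(0)=0$. For $u_0\in H$ and $z\in\X_T$ with $z(0)=0$, the problem
\be\label{veq}
v'+Av+B(v+z,v+z)=0,\qquad v(0)=u_0
\ee
has a unique solution $v\in\W_T$, which is bounded in $\W_T$ when the data are bounded. The map $S(u_0,z)=v+z$ is Lipschitz from bounded sets into $\X_T$. These standard facts follow from the Galerkin method, the estimate $\frac d{dt}\|v\|^2+\gamma\|v\|_V^2\le C\|z\|_4^4(1+\|v\|^2)$, and Lemma \ref{linear} below; compare \cite{bl}.

The solution of \eqref{ns} is $u=S(u_0,Z)$, where
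$$dZ+AZ\,dt=f\,dt+\sigma\,dW,\qquad Z(0)=0 .$$
Here $Z$ is a Gaussian element of $\X_T$ with $\E\|Z\|_{\X_T}^2\le C_T(\|f\|_{V'}^2+\|\sigma\|_{HS}^2)$. Thus \eqref{ns} defines a Feller transition function $P_t$ on $H$.

\section{Uniform estimates of solutions}

Fix $\beta>0$ with $\|f\|_{V'}\le\beta$ and $\|\sigma\|_{HS}\le\beta$. From now on,
$$b=\beta^2\Big(1+\frac2\gamma\Big),\qquad\alpha=\min\Big\{\frac12,\frac{\gamma^3}{32\beta^2}\Big\},\qquad\eta=\frac{4\alpha}{\gamma^2},\qquad C_0=e^{\eta b/\gamma}.$$
For $q\in\X_T$, put $\Gamma(q)=\exp(\gamma^{-1}\int_0^T\|q\|_V^2dt)$. The first two lemmas are the usual energy estimates.

\begin{lem}\label{moments}
The solution of \eqref{ns} satisfies
$$\big(\E\Psi(u(t))^2\big)^{1/2}\le C_0\exp\big(\eta e^{-\gamma t}\|u_0\|^2\big),\qquad
\E\,\Gamma(u)^{4\alpha}\le e^{\eta bT}\Psi(u_0).$$
In particular, \eqref{h1} holds.
\end{lem}

\begin{proof}
By It\^o's formula, $d\|u\|^2+\frac32\gamma\|u\|_V^2dt\le b\,dt+dM$, where $M$ is a local martingale with $d\la M\ra\le4\beta^2\|u\|^2dt$. Since $2\eta\le\gamma/(4\beta^2)$, the exponential supermartingale inequality gives
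\be\label{mart}
\E\exp\Big(\int_0^t\vartheta\,dM-\frac\gamma2\int_0^t\vartheta\|u\|^2ds\Big)\le1
\ee
for every deterministic function $0\le\vartheta\le2\eta$. The two estimates follow on taking $\vartheta(s)=2\eta e^{\gamma(s-t)}$ and $\vartheta=\eta$.
\end{proof}

\begin{lem}\label{linear}
Let $p,q\in\X_T$, $\zeta\in H$ and $k\in L^2(0,T;V')$. The problem
\be\label{lin}
w'+Aw+B(p,w)+B(w,q)=k,\qquad w(0)=\zeta
\ee
has a unique solution in $\W_T$, which is bounded when the data are bounded. Moreover,
\begin{gather}
\frac d{dt}\|w\|^2+\gamma\|w\|_V^2\le\frac2\gamma\|q\|_V^2\|w\|^2+2\la k,w\ra,\label{lin1}\\
\|w(T)\|^2\le\Gamma(q)^2\big(\|\zeta\|^2+\gamma^{-1}\|k\|_{L^2(0,T;V')}^2\big).\label{lin2}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{bil}, $|\la B(w,q),w\ra|\le\|\nabla q\|\|w\|_4^2\le\frac\gamma2\|w\|_V^2+\frac1\gamma\|q\|_V^2\|w\|^2$. This gives \eqref{lin1}. The rest follows from Gronwall's lemma and the Galerkin method.
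\end{proof}

If $q=S(u_0,z)$ and $p=S(u_0+\zeta,z+Lk)$, then the solution of \eqref{lin} is $p-q$. So the lemma applies to differences of solutions as well as to the linearization.

We come to the cut-off argument. Let $D_R=D\cap\{|x|<R\}$. A sequence is said to converge {\it locally} if it converges in $L^2((0,T)\times D_R)$ for every $R$.

\begin{lem}\label{cut}
(i) A weakly convergent sequence in $\W_T$ converges locally.

(ii) Suppose $p_n$ is bounded in $\X_T$ and tends to $0$ locally. Then for every $q\in\X_T$, both $B(p_n,q)$ and $B(q,p_n)$ tend to $0$ strongly in $L^2(0,T;V')$.
\end{lem}

\begin{proof}
(i) Given $\epsilon,R>0$, there is $m$ such that
$$\|v\|_{L^2(D_R)}\le\epsilon\|v\|_V+m\|\Pi_mv\|\quad\mbox{for all } v\in V.$$
Otherwise we would find unit vectors in $V$ that tend weakly to $0$ and have norm at least $\epsilon$ in $L^2(D_R)$. After extension by zero, this contradicts Rellich's theorem. If $v_n\rightharpoonup0$ in $\W_T$, then $\Pi_mv_n(t)\to0$ for every $t$, boundedly, and (i) follows.

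(ii) Let $G_R=\{(t,x)\in Q_T:|x|\ge R\mbox{ or }|q(t,x)|\ge R\}$. Then
$$\big\||p_n||q|\big\|_{L^2(Q_T)}\le R\|p_n\|_{L^2((0,T)\times D_R)}+\|p_n\|_{L^4(Q_T)}\|q\|_{L^4(G_R)}.$$
The last term tends to $0$ as $R\to\infty$, uniformly in $n$. For fixed $R$, the other term tends to $0$ as $n\to\infty$. Now use \eqref{bil}.
\end{proof}

The next lemma controls the part of a solution that is lost in a weak limit. It is related to the energy equation method of \cite{ros,bl}. The point is that the second bound does not grow with $T$.

\begin{lem}\label{tail}
Let $u_{0,n}\rightharpoonup u_0$ in $H$ and $z_n\to z$ in $\X_T$. Put $u_n=S(u_{0,n},z_n)$ and $u=S(u_0,z)$. Then $u_n\to u$ locally, and
$$\|u_n(T)-u(T)\|\le e^{-\gamma T}\|u_{0,n}\|+o(1),\qquad
\int_0^T\|u_n-u\|_V^2dt\le\frac{\|u_{0,n}\|^2}{2\gamma}+o(1).$$
\end{lem}

\begin{proof}
The functions $v_n=u_n-z_n$ are bounded in $\W_T$. Along a weakly convergent subsequence, $u_n$ converges locally by Lemma \ref{cut}(i). The tensors $u_n\otimes u_n$ are bounded in $L^2(Q_T)$, so they converge weakly to the square of the limit. We can thus pass to the limit in \eqref{veq}. By uniqueness, the whole sequence $u_n$ converges locally to $u$.

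Let $d_n=u_n-u$ and $r_n=d_n-(z_n-z)\in\W_T$. Then
$$r_n'+Ar_n+B(r_n,r_n)=-B(d_n,u)-B(u,d_n)+\big(B(r_n,r_n)-B(d_n,d_n)\big).$$
The right side tends to $0$ in $L^2(0,T;V')$, by Lemma \ref{cut}(ii) and because $r_n-d_n\to0$ in $L^4(Q_T)$. Hence $\frac d{dt}\|r_n\|^2+2\gamma\|r_n\|_V^2$ is bounded above by a sequence that tends to $0$ in $L^1(0,T)$. Since $\|r_n(0)\|^2=\|u_{0,n}\|^2-\|u_0\|^2+o(1)$, both estimates follow.
\end{proof}

We now prove a similar result for differences of solutions. Put
$$\theta(u_0)=\exp\Big(-\frac{\gamma T}2+\frac{\|u_0\|^2}{2\gamma^2}\Big).$$

\begin{lem}\label{diff}
In the setting of Lemma \ref{tail}, let $p_n$ be bounded in $\X_T$ and converge locally to $u$. Suppose $\zeta_n\rightharpoonup\zeta$ in $H$, $\|\zeta_n\|\le1$, and $k_n\to k$ in $L^2(0,T;V')$. Let $w_n$ and $w$ solve \eqref{lin} with data $(p_n,u_n,\zeta_n,k_n)$ and $(u,u,\zeta,k)$. Then
$$\|w_n(T)-w(T)\|\le\theta(u_{0,n})+o(1).$$
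\end{lem}

\begin{proof}
As in the preceding proof, $y_n=w_n-w$ is bounded in $\W_T$ and tends to $0$ locally. It satisfies
$$y_n'+Ay_n+B(p_n,y_n)+B(y_n,u_n-u)=k_n-k-B(p_n-u,w)-B(w,u_n-u)-B(y_n,u).$$
By Lemma \ref{cut}(ii), the right side tends to $0$ in $L^2(0,T;V')$. Inequality \eqref{lin1} with $q=u_n-u$ therefore gives
$$\|y_n(T)\|\le e^{-\gamma T/2}\,\Gamma(u_n-u)\,\|\zeta_n-\zeta\|+o(1).$$
Finally, $\|\zeta_n-\zeta\|\le1+o(1)$, and Lemma \ref{tail} bounds $\Gamma(u_n-u)$.
\end{proof}

For a closed subspace $E\subseteq H$, let $\K(E)$ be the set of bounded finite-rank operators from $H$ to $L^2(0,T;E)$. Given $K\in\K(H)$, let $J(u_0,z,K)$ be the operator $\zeta\mapsto w(T)$, where $w$ solves \eqref{lin} with $p=q=S(u_0,z)$ and $k=K\zeta$. By Lemma \ref{linear}, it is norm continuous in $(u_0,z,K)$. For $0\ne\xi\in H$, put
$$I(u_0,z,K,\xi)=\frac{\|S(u_0+\xi,z+LK\xi)(T)-S(u_0,z)(T)\|}{\|\xi\|}.$$
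It follows from \eqref{lin2} that
\be\label{crude}
\max\big\{\|J(u_0,z,K)\|,\ I(u_0,z,K,\xi)\big\}\le\Gamma(S(u_0,z))\,(1+\gamma^{-1/2}\|K\|).
\ee

\begin{lem}\label{usc}
Let $u_{0,n}\rightharpoonup u_0$, $z_n\to z$, $0\ne\xi_n\to0$ and $K\in\K(H)$. Then
$$\max\big\{\|J(u_{0,n},z_n,K)\|,\ I(u_{0,n},z_n,K,\xi_n)\big\}\le\|J(u_0,z,K)\|+\theta(u_{0,n})+o(1).$$
\end{lem}

\begin{proof}
For the first quantity, take $p_n=u_n$ and unit vectors $\zeta_n$ at which the operator norm is attained up to $1/n$. For the second, take $\zeta_n=\xi_n/\|\xi_n\|$ and $p_n=S(u_{0,n}+\xi_n,z_n+LK\xi_n)$, which converges locally to $u$ by Lemma \ref{tail}. Every subsequence has a further subsequence along which $\zeta_n\rightharpoonup\zeta$ with $\|\zeta\|\le1$. Since $K$ has finite rank, $K\zeta_n\to K\zeta$ strongly, and Lemma \ref{diff} applies.
\end{proof}

\section{Exponential mixing for Navier-Stokes equations on unbounded domains}

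We now derive \eqref{h2} and \eqref{h3} from two qualitative control properties.

\begin{defn}
Let $E$ be a closed subspace of $H$.

(i) The pair $(u_0,z)$ is $E$-controllable on $[0,T]$ if for all $\zeta\in H$ and $r>0$ there is $k\in L^2(0,T;E)$ such that the solution of \eqref{lin} with $p=q=S(u_0,z)$ satisfies $\|w(T)\|<r$.

(ii) A point $u_*\in H$ is $E$-accessible if for all $R,r>0$ and all sufficiently large $t$, every $u_0$ with $\|u_0\|\le R$ admits $k\in L^2(0,t;E)$ such that $\|S(u_0,L(f+k))(t)-u_*\|<r$.
\end{defn}

\begin{lem}\label{stab}
If $(u_0,z)$ is $E$-controllable on $[0,T]$, then $\|J(u_0,z,K)\|<2\theta(u_0)$ for some $K\in\K(E)$.
\end{lem}

\begin{proof}
Write $J_0=J(u_0,z,0)$. Lemma \ref{diff} with $p_n=u_n=u$ shows that $\limsup\|J_0\zeta_n\|\le\theta(u_0)$ whenever $\|\zeta_n\|\le1$ and $\zeta_n\rightharpoonup0$. So $\|J_0(1-\Pi_m)\|<\frac32\theta(u_0)$ for some $m$. For each $j\le m$, choose a control $k_j$ that steers $e_j$ to a vector of norm less than $\theta(u_0)/(2m)$. Then $K\zeta=\sum_{j\le m}(\zeta,e_j)k_j$ has the required property.
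\end{proof}

The following lemma is the central step. It requires no bound on the cost of the controls.

\begin{lem}\label{main}
There are $T,R,\epsilon>0$, depending only on $\gamma$ and $\beta$, such that \eqref{h3} holds whenever
\be\label{good}
\PP\big\{\|J(u_0,Z,K)\|<4\theta(u_0)\mbox{ for some }K\in\K(E_\sigma)\big\}>1-\epsilon
\quad\mbox{for all }\|u_0\|\le R .
\ee
\end{lem}

\begin{proof}
Put $\kappa=1/(4C_0^2)$, and define $T,R,\epsilon$ by
$$e^{-\alpha\gamma T}=\kappa/8,\qquad\kappa e^{\eta R^2}=e^{\eta bT/2},\qquad\epsilon^{1/2}e^{\eta bT/2}=\kappa/8 .$$
Then $e^{-\gamma T}\le1/4$ and $\theta^{2\alpha}=\frac\kappa8\Psi^{1/4}$. For the points $u_0$ and $u_0+\xi$, we shall take
$$Y=S(u_0,Z)(T),\qquad Y'=S(u_0+\xi,Z+LK\xi)(T),$$
with a random operator $K$ such that
\be\label{goal}
\E\,I(u_0,Z,K,\xi)^{2\alpha}\le\kappa\Psi(u_0)^{3/2}.
\ee
By Lemma \ref{moments}, $(\E\Psi(Y)^2)^{1/2}\le C_0\Psi(u_0)^{1/4}$. So \eqref{goal} and the Cauchy-Schwarz inequality give the second inequality in \eqref{h3}.

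If $\|u_0\|>R$, take $K=0$. Then $Y'$ has the correct law. By \eqref{crude} and Lemma \ref{moments}, the left side of \eqref{goal} is at most $e^{\eta bT/2}\Psi(u_0)^{1/2}\le\kappa\Psi(u_0)^{3/2}$. It remains to treat the ball $\mathbb B=\{\|u_0\|\le R\}$, which is compact and metrizable in the weak topology.

\smallskip
{\it Step 1. One initial datum.} Fix $u_0\in\mathbb B$ and an orthonormal basis $(h_i)$ of $L^2(0,T;\ell^2)$. The variables $\omega_i=\int_0^T(h_i,dW)_{\ell^2}$ are independent standard Gaussians, and they determine $W$ on $[0,T]$. For an $m\times m$ matrix $G$, put
$$K_G\zeta=\sum_{i,j\le m}G_{ij}(\zeta,e_j)\,\sigma h_i .$$
As $G$ ranges over the rational matrices of all sizes, these operators are dense in $\K(E_\sigma)$. By \eqref{good}, there is a finite list of matrices such that, with probability greater than $1-\epsilon$, one of them satisfies $\|J(u_0,Z,K_G)\|<4\theta(u_0)$. Let $G$ be the first such matrix, and let $G=0$ if there is none. Since $2\alpha\le1$,
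$$\E\|J(u_0,Z,K_G)\|^{2\alpha}\le4\theta(u_0)^{2\alpha}+\epsilon^{1/2}\big(\E\,\Gamma(S(u_0,Z))^{4\alpha}\big)^{1/2}\le\tfrac58\kappa\Psi(u_0)^{3/2}.$$
The bounded random matrix $G$ is a limit in probability of uniformly bounded, smooth, compactly supported functions of $(\omega_1,\dots,\omega_m)$, with $m\to\infty$. We pad these matrices with zeros and use \eqref{crude} to pass to the limit. This gives $m$ and $g\in C_c^\infty(\R^m;\R^{m\times m})$ such that $K=K_{g(\omega)}$, with $\omega=(\omega_1,\dots,\omega_m)$, satisfies
\be\label{step1}
\E\|J(u_0,Z,K)\|^{2\alpha}\le\tfrac34\kappa\Psi(u_0)^{3/2}.
\ee

{\it Step 2. A weak neighborhood.} We claim that this $K$ satisfies \eqref{goal} for all initial data in a weak neighborhood of $u_0$ in $\mathbb B$ and all $\xi\neq0$ in a ball about $0$. If not, there are $u_{0,n}\rightharpoonup u_0$ in $\mathbb B$ and $\xi_n\to0$ such that $I_n=I(u_{0,n},Z,K,\xi_n)$ satisfies $\E I_n^{2\alpha}>\kappa\Psi(u_{0,n})^{3/2}$. Lemma \ref{usc}, applied to each sample, gives
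$$\big(I_n^{2\alpha}-\|J(u_0,Z,K)\|^{2\alpha}-\theta(u_{0,n})^{2\alpha}\big)_+\to0\quad\mbox{almost surely}.$$
These variables have bounded second moments by \eqref{crude} and Lemma \ref{moments}, so they tend to $0$ in mean. Since $\Psi(u_0)\le\liminf\Psi(u_{0,n})$, inequality \eqref{step1} yields
$$\E I_n^{2\alpha}\le\tfrac78\kappa\Psi(u_{0,n})^{3/2}+o(1).$$
As $\Psi\ge1$, this is a contradiction.

\smallskip
{\it Step 3. The law of $Y'$.} The pair $(Z,\omega)$ is Gaussian, and the equation for $Z$ gives $\E[\omega_iZ]=L\sigma h_i$. Hence
\be\label{split}
Z=\tilde Z+\sum_{i\le m}\omega_iL\sigma h_i,\qquad\mbox{with $\tilde Z$ independent of $\omega$}.
\ee
Adding $LK\xi$ to $Z$ replaces $\omega$ in \eqref{split} by $\omega+g(\omega)y$, where $y_j=(\xi,e_j)$. By Proposition \ref{shift}, $\|\Law(Z+LK\xi)-\Law Z\|_{TV}\le C_g\|\xi\|$. This gives the first inequality in \eqref{h3} with constant $C_g$.

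Finitely many of the neighborhoods in Step 2 cover $\mathbb B$. Thus $\delta_0$ and $C_1$ can be chosen independently of $u_0$.
\end{proof}

\begin{lem}\label{access}
If $u_*$ is $E_\sigma$-accessible, then \eqref{h2} holds.
\end{lem}

\begin{proof}
The support of $\Law Z$ in $\X_t$ contains the mean $Lf$. By \eqref{split}, it is invariant under translation by multiples of each $L\sigma h_i$. It therefore contains $L(f+k)$ for all $k\in L^2(0,t;E_\sigma)$.

Given $R$ and $r$, take $t$ as in the definition of accessibility, with $Re^{-\gamma t}<r$. Suppose the infimum in \eqref{h2}, with $2r$ in place of $r$, is zero. Choose a minimizing sequence $u_{0,n}\rightharpoonup u_0$. The event $\{\|S(u_0,Z)(t)-u_*\|<r\}$ has positive probability. On this event, Lemma \ref{tail} gives $\|S(u_{0,n},Z)(t)-u_*\|<2r$ for large $n$. This contradicts Fatou's lemma.
\end{proof}

Theorem \ref{abstract} and Lemmas \ref{moments}, \ref{stab}, \ref{main} and \ref{access} together prove our criterion.

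\begin{thm}\label{crit}
Assume \eqref{coer}. Suppose there is an $E_\sigma$-accessible point, and that for all $u_0\in H$ and $T>0$ the pair $(u_0,Z)$ is almost surely $E_\sigma$-controllable on $[0,T]$. Then \eqref{ns} is exponentially mixing.
\end{thm}

Because \eqref{good} allows an exceptional event, the same lemmas apply to finitely many forced modes.

\begin{thm}\label{modes}
Assume \eqref{coer}, and let $\mathcal C$ be a compact subset of $V'\times HS(\ell^2,H)$. There is $N$ such that \eqref{ns} is exponentially mixing for every $(f,\sigma)\in\mathcal C$ with $H_N\subseteq E_\sigma$. In particular, it is exponentially mixing for every $f\in V'$ if $\sigma$ has dense range.
\end{thm}

\begin{proof}
Choose one $\beta$ for all of $\mathcal C$, and take $T,R,\epsilon$ from Lemma \ref{main}. The law of $Z$ depends continuously on $(f,\sigma)$. By Prokhorov's theorem, there is a compact set $\mathcal Z\subset\{z\in\X_T:z(0)=0\}$ with $\PP\{Z\in\mathcal Z\}>1-\epsilon$ for all $(f,\sigma)\in\mathcal C$.

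Every pair $(u_0,z)$ is $H$-controllable. Indeed, if $w$ solves \eqref{lin} with $k=0$, then $(1-t/T)w$ solves it with $k=-w/T$. By Lemma \ref{stab} and approximation, there are $N$ and $K\in\K(H_N)$ with $\|J(u_0,z,K)\|<2\theta(u_0)$. If $u_{0,n}\rightharpoonup u_0$ and $z_n\to z$, Lemma \ref{usc} then gives
$$\|J(u_{0,n},z_n,K)\|\le3\theta(u_{0,n})+o(1).$$
Since $\theta\ge e^{-\gamma T/2}$, the inequality $\|J(\cdot,\cdot,K)\|<4\theta$ holds in a neighborhood of $(u_0,z)$ in the compact space $\mathbb B\times\mathcal Z$. A finite covering gives one $N$ such that $H_N\subseteq E_\sigma$ implies \eqref{good}.

Enlarge $N$ so that every $f$ occurring in $\mathcal C$ admits $k\in H_N$ with $\|f+k\|_{V'}\le\gamma^2/8$. By \eqref{bil} and \eqref{coer}, the map $u\mapsto A^{-1}(f+k-B(u,u))$ is a contraction of the ball $\{\|u\|_V\le\gamma/4\}$. Let $u_*$ be its fixed point. Inequality \eqref{lin1} with $q=u_*$ gives
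$$\|S(u_0,L(f+k))(t)-u_*\|\le e^{-\gamma t/4}\|u_0-u_*\|,$$
so $u_*$ is $H_N$-accessible. Lemmas \ref{moments}, \ref{main} and \ref{access} now verify the hypotheses of Theorem \ref{abstract}.
\end{proof}

As noted in \cite{zhao}, the noise coefficients admitted there form a compact subset of $\ell^2$. So Theorem \ref{modes} covers the finite-energy setting of that paper, with an exponential rate in place of a polynomial one.

\section{Exponential mixing for band-limited noise}

We treat two cases together: the pipe with a flux satisfying \eqref{flux}, where we put $d=1$, and the plane with $U=0$ and $a>0$, where we put $d=2$. A hat denotes the Fourier transform in the first $d$ variables. A {\it band} is a nonempty open set $\Lambda\subseteq\R^d$ with $\Lambda=-\Lambda$, and
$$H_\Lambda=\{u\in H:\ \hat u=0\mbox{ at almost every frequency outside }\Lambda\}.$$

In the pipe, every $\varphi\in H$ equals $\nabla^\perp\psi$ with $\psi\in H_0^1(D)$. In the plane, $\hat\varphi=i\xi^\perp\hat\psi$ with $|\xi|\hat\psi\in L^2$. Let $\cS_\Lambda$ consist of the real fields $\nabla^\perp G$ with $\hat G\in C_c^\infty(\Lambda\times(-1,1))$ or $\hat G\in C_c^\infty(\Lambda)$, respectively. This space is dense in $H_\Lambda$. Since $A$ commutes with translations, $A\cS_\Lambda\subseteq H_\Lambda$.

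Put $\B(g,h,\varphi)=\la B(g,h)+B(h,g),\varphi\ra$. For fixed $g\in\cS_\Lambda$,
\be\label{tri}
|\B(g,h,\varphi)|\le C_g\min\{\|h\|_V\|\varphi\|,\ \|h\|\|\varphi\|_V\}.
\ee

\begin{lem}\label{algebra}
Let $\Lambda,\Lambda'$ be bands and $\varphi\in H$. If $\B(g,h,\varphi)=0$ for all $g\in\cS_\Lambda$ and $h\in\cS_{\Lambda'}$, then $\varphi\perp H_{\Lambda+\Lambda'}$.
\end{lem}

\begin{proof}
The bands are symmetric, so the hypothesis extends by bilinearity to complex stream functions. For $g=\nabla^\perp G$ and $h=\nabla^\perp F$, the curl of $(g\cdot\nabla)h+(h\cdot\nabla)g$ is $g\cdot\nabla\Delta F+h\cdot\nabla\Delta G$.

In the plane, Plancherel's formula shows that the locally integrable function
$$(\xi^\perp\cdot\xi')(|\xi|^2-|\xi'|^2)\,\overline{\hat\psi(\xi+\xi')}$$
has zero integral against every product $\hat G(\xi)\hat F(\xi')$. So it vanishes almost everywhere on $\Lambda\times\Lambda'$.

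In the pipe, take $\hat G=p(\xi)\chi(x_2)$ and $\hat F=q(\xi')\phi(x_2)$. The same argument shows that, for almost every $(\xi,\xi')\in\Lambda\times\Lambda'$, the function $y=\hat\psi(\xi+\xi',\cdot)$ is orthogonal to
$$\xi\chi(\phi'''-\xi'^2\phi')-\xi'\chi'(\phi''-\xi'^2\phi)+\xi'\phi(\chi'''-\xi^2\chi')-\xi\phi'(\chi''-\xi^2\chi).$$
By separability, this holds simultaneously for all $\chi,\phi\in C_c^\infty(-1,1)$. We may assume $\xi\xi'(\xi^2-\xi'^2)\ne0$. Taking $\chi=1$ near the support of $\phi$ gives $y'''+(\xi^2-\xi'^2)y'=0$. Exchanging their roles gives $y'''-(\xi^2-\xi'^2)y'=0$. Hence $y'=0$, and $y=0$ because $y\in H^1_0(-1,1)$.

In both cases, $\hat\psi$ vanishes at $\xi+\xi'$ for almost every $(\xi,\xi')\in\Lambda\times\Lambda'$. Since the bands are open, Fubini's theorem shows that it vanishes almost everywhere on $\Lambda+\Lambda'$.
\end{proof}

The linearized equation is handled by a quadratic variation argument of the kind used by Mattingly and Pardoux \cite{mp}.

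\begin{lem}\label{hor}
Let $f\in H$, $\sigma\in HS(\ell^2,V)$, and $H_\Lambda\subseteq E_\sigma$ for some band $\Lambda$. For all $u_0\in H$ and $T>0$, the pair $(u_0,Z)$ is almost surely $E_\sigma$-controllable on $[0,T]$.
\end{lem}

\begin{proof}
Write $X=\sigma W=\sum_j\sigma_jW_j$ and $u=S(u_0,Z)$. In both geometries the Stokes operator has domain $V\cap H^2$. The usual $H^1$ estimate therefore shows that, almost surely,
$$u\in C([t_0,T];V)\cap L^2(t_0,T;H^2),\qquad u-X\in H^1(t_0,T;H)\qquad\mbox{for all } t_0>0.$$

Let $\Delta_iX$ be the increments of $X$ along the dyadic partitions $(t_i)$ of $[0,T]$. Almost surely, $\sum_i\|\Delta_iX\|_V^2$ remains bounded, and
\be\label{qv}
\sum_{s\le t_i<t}(\Delta_iX,F(t_i))_V^2\to\int_s^t\sum_j(\sigma_j,F(r))_V^2\,dr
\ee
for all partition points $s<t$ and all constant $F$ in a countable dense subset of $V$. Fix a sample with all these properties. By uniform approximation with step functions, \eqref{qv} then holds for every continuous $F:[s,t]\to V$. No adaptedness of $F$ is needed.

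It suffices to show that the states reachable from $\zeta=0$ in \eqref{lin}, with $p=q=u$, are dense. Let $\varphi_T$ be orthogonal to them, and let $\varphi\in\W_T$ solve the adjoint problem
$$\la\varphi',w\ra=\la Aw,\varphi\ra+\B(w,u,\varphi)\quad(w\in V),\qquad\varphi(T)=\varphi_T.$$
By duality, $\varphi(t)\perp E_\sigma$ for all $t$. We have $|\B(w,u,\varphi)|\le2\|u\|_\infty\|\nabla\varphi\|\|w\|$ and $u\in L^2(t_0,T;L^\infty)$. So the $H^1$ estimate also gives $\varphi\in C([s,t];V)\cap H^1(s,t;H)$ for $0<s<t<T$.

Let $\Lambda_n$ be the sum of $n$ copies of $\Lambda$. Suppose $\varphi(t)\perp H_{\Lambda_n}$ on $(0,T)$, as is true for $n=1$. Let $g\in\cS_{\Lambda_n}$. Differentiating $(\varphi,g)=0$ and using $Ag\in H_{\Lambda_n}$, we get $\B(g,u,\varphi)=0$, that is,
$$\B(g,X,\varphi)=-\B(g,u-X,\varphi).$$
By \eqref{tri}, the right side is absolutely continuous on $[s,t]$, so its quadratic variation is zero. The left side equals $(X,F)_V$, where $F\in H^1(s,t;V)$ is defined by $(h,F)_V=\B(g,h,\varphi)$. Since $F$ is continuous and of bounded variation, the quadratic variation of $(X,F)_V$ is the limit in \eqref{qv}. Hence $\B(g,\sigma_j,\varphi(t))=0$ for all $j$ and all $t\in(0,T)$.

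By \eqref{tri}, we may replace $\sigma_j$ by any element of $E_\sigma$, and in particular of $\cS_\Lambda$. Lemma \ref{algebra} then gives $\varphi(t)\perp H_{\Lambda_{n+1}}$. Since $\Lambda_2$ is a neighborhood of $0$, the sets $\Lambda_n$ cover $\R^d$. Thus $\varphi=0$ and $\varphi_T=0$.
\end{proof}

For the nonlinear equation we use rapidly oscillating controls, following Agrachev and Sarychev \cite{as}.

\begin{lem}\label{global}
For every band $\Lambda$ and every $f\in V'$, the point $0$ is $H_\Lambda$-accessible.
\end{lem}

\begin{proof}
Put $\Lambda^+=\Lambda\cup(\Lambda+\Lambda)$.

\smallskip
{\it Step 1.} We claim that $H_{\Lambda^+}$ lies in the closure of the convex cone of finite sums
\be\label{cone}
k_0-\sum_jB(g_j,g_j),\qquad k_0\in H_\Lambda,\quad g_j\in\cS_\Lambda .
\ee
By the Hahn-Banach theorem, it suffices to take $\varphi\in H$ with $\varphi\perp H_\Lambda$ and $Q(g):=(B(g,g),\varphi)\ge0$ on $\cS_\Lambda$, and to show that $\varphi\perp H_{\Lambda+\Lambda}$. By polarization and Lemma \ref{algebra}, this follows if $Q$ vanishes on $\cS_\Lambda$.

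Fix $g=(g^1,g^2)\in\cS_\Lambda$. In the plane, let $\tilde g=0$. In the pipe, let $\tilde g(x)=(-g^1,g^2)(-x_1,x_2)$, which belongs to $\cS_\Lambda$. Up to a gradient,
$$\dv(g\otimes g+\tilde g\otimes\tilde g)=\sum_{i\le d}\partial_iF_i$$
with smooth, rapidly decreasing fields $F_i$. In the plane this is immediate. In the pipe, subtract the multiple of the identity that removes the $(2,2)$ entry of the tensor. The off-diagonal entry is odd in $x_1$, so it is the $x_1$-derivative of a rapidly decreasing function, and the formula follows.

Let $\tau_s$ denote translation by $s\in\R^d$. The continuous function $Q(\tau_sg)+Q(\tau_s\tilde g)\ge0$ is then the divergence of the field with components $-(\tau_sF_i,\varphi)$. This field belongs to $L^2(\R^d)$ by Young's inequality. Since $d\le2$, there are cut-off functions $\chi_n\ge0$ with $\chi_n\to1$ pointwise and $\|\nabla\chi_n\|_{L^2(\R^d)}\to0$. Testing with them shows that the function vanishes identically. So $Q(g)=0$.

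\smallskip
{\it Step 2.} Let $k$ be a constant control of the form \eqref{cone}, and let $y=S(u_0,L(f+k))$ on $[0,\tau]$. Put
$$\zeta_n(t)=\sqrt2\sum_{j\ge1}g_j\sin(2\pi jnt/\tau),\qquad k_n=k_0+\zeta_n'+A\zeta_n .$$
The control $k_n$ takes values in $H_\Lambda$, and $L(f+k_n)=L(f+k_0)+\zeta_n$ is bounded in $\X_\tau$. Substitution gives $y+\zeta_n=S(u_0,L(f+k_n)+LR_n)$, where
$$R_n=B(y,\zeta_n)+B(\zeta_n,y)+B(\zeta_n,\zeta_n)-\sum_jB(g_j,g_j).$$
This is a finite sum of terms $F_n$, each a fixed $F\in L^2(0,\tau;V')$ multiplied by a sine or cosine whose frequency tends to infinity. If $F\in C^1([0,\tau];V)$, then $G_n=\int_0^tF_n\,ds$ tends to $0$ in $C([0,\tau];V)$, so $LF_n=G_n-LAG_n\to0$ in $\X_\tau$. By density, the same holds for every $F$. Thus $LR_n\to0$. Since $S$ is Lipschitz on bounded sets and $\zeta_n(\tau)=0$, we obtain $S(u_0,L(f+k_n))(\tau)\to y(\tau)$.

\smallskip
{\it Step 3.} Apply the first two steps to piecewise constant controls. They show that, at any fixed time, $H_\Lambda$-valued and $H_{\Lambda^+}$-valued controls have reachable sets with the same closure. The iterates of $\Lambda\mapsto\Lambda^+$ exhaust $\R^d$, so this closure contains every state reachable by a control in $L^2(0,t;V')$. One such state is $0$, because every path in $\W_t$ from $u_0$ to $0$ is produced by such a control.
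\end{proof}

Lemmas \ref{hor} and \ref{global} verify the hypotheses of Theorem \ref{crit}, and we obtain the following result.

\begin{thm}\label{band}
Let $\nu>0$. Consider the pipe with a flux satisfying \eqref{flux}, or the plane with $a>0$. Suppose $f\in H$, $\sigma\in HS(\ell^2,V)$, and $H_\Lambda\subseteq E_\sigma$ for some band $\Lambda$. Then \eqref{ns} is exponentially mixing.
\end{thm}

\section{Exponential mixing for infinite-energy pipe flow}

In this section $D$ is the pipe and \eqref{flux} holds. Put $D^s=(s,s+1)\times(-1,1)$ and $\|w\|_{l,b}=\sup_s\|w\|_{H^l(D^s)}$. Let $V_b$ consist of the divergence-free fields with $\|w\|_{1,b}<\infty$ that vanish on $\partial D$ and have zero flux. For $w_0\in V_b$, let $U+w$ be the solution of the unforced equation with flux $\Phi$ and initial value $U+w_0$.

We use the following results of Anthony and Zelik \cite{az}. This solution exists globally and is unique among uniformly local weak solutions. If $\|w_0\|_{0,b}\le R$, their dissipative and smoothing estimates give $\|w(t)\|_{2,b}\le C_{R,t_0}$ for $t\ge t_0>0$. The Leray projector is bounded in $\|\cdot\|_{0,b}$, so $\|\partial_tw\|_{0,b}$ is bounded for these times as well.

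If $\|w_0\|_{1,b}\le R$, then $\|w(t)\|_{1,b}\le C_R$ also near $t=0$. This is the usual contraction argument for strong solutions, based on the linear estimates in \cite[Section 2]{az}. It is carried out in the supremum over $s$ of the norms of $L^\infty(0,t_0;H^1(D^s))\cap L^2(0,t_0;H^2(D^s))$, where the convective terms gain a factor $t_0^{1/4}$ by Agmon's inequality.

\begin{lem}\label{decay}
There is $\kappa_0>0$ such that $\|w(t)\|_{1,b}\le C_Re^{-\kappa_0t}$ whenever $t\ge0$ and $\|w_0\|_{1,b}\le R$.
\end{lem}

\begin{proof}
Suppose $\|w(t)\|_\infty\le M$ for $t\ge t_1\ge1$. This holds with $t_1=1$ and $M=C_R$. Write $w=\nabla^\perp\psi$, with $\psi=0$ on $\partial D$. For $s\in\R$ and small $\epsilon>0$, put
$$\rho=\exp\big(-\epsilon\sqrt{1+(x_1-s)^2}\big),\qquad X=\|\rho\nabla w\|^2,\qquad Y=\|\rho\,\partial_tw\|^2 .$$
Then $|\rho'|+|\rho''|\le C\epsilon\rho$. The Poincar\'e inequality on cross-sections gives $\|\rho\psi\|^2+\|\rho w\|^2\le CX$ and $\|\rho\,\partial_t\psi\|^2\le CY$. Moreover, $\nabla^\perp(\rho^2\psi)=\rho^2w+r$, where $r=\psi\nabla^\perp(\rho^2)$ and $\partial_tr$ vanish on $\partial D$, and
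$$\|\rho^{-1}r\|+\|\rho^{-1}\nabla r\|\le C\epsilon X^{1/2},\qquad
\|\rho^{-1}\partial_tr\|+\|\rho^{-1}\nabla\partial_tr\|\le C\epsilon Y^{1/2}.$$

Test the equation for $w$ with $\rho^2w+r$, which eliminates the pressure. The transport term tested with $\rho^2w$ equals $-\frac12\int_D|w|^2(U+w)\cdot\nabla(\rho^2)\,dx$, whose modulus is at most $C_M\epsilon X$. Applying \eqref{coer} to $\nabla^\perp(\rho\psi)\in V$ gives
$$\nu X+((w\cdot\nabla)U,\rho^2w)\ge(\gamma-C\epsilon)X.$$
All remaining terms contain $r$ or a derivative of $\rho$. Hence
\be\label{w1}
\frac d{dt}\|\rho w\|^2+2\gamma X\le C_M\epsilon(X+Y).
\ee

Next test with $\rho^2\partial_tw+\partial_tr$. The viscous term equals
$$\frac\nu2\frac{dX}{dt}+\nu\big((\rho^2)'\partial_1w,\partial_tw\big)+\nu(\nabla w,\nabla\partial_tr),$$
and the convective terms are bounded by $C_M(XY)^{1/2}$. So, for small $\epsilon$,
\be\label{w2}
\nu\frac{dX}{dt}+Y\le C_MX .
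\ee

Multiply \eqref{w2} by $\lambda=\gamma/C_M$ and add \eqref{w1}. For $\epsilon$ small in terms of $M$, we get
$$\frac d{dt}\big(\|\rho w\|^2+\lambda\nu X\big)\le-\frac\gamma2X\le-c_M\big(\|\rho w\|^2+\lambda\nu X\big).$$
This is uniform in $s$, so $\|w(t)\|_{1,b}$ decays exponentially at a rate depending only on $M$. Interpolation with the bound on $\|w\|_{2,b}$ shows that $\|w(t)\|_\infty\le1$ after a time depending only on $R$. Repeating the argument with $M=1$ makes the rate independent of $R$.
\end{proof}

Put $m(t)=\|w(t)\|_{1,b}$. Summing Ladyzhenskaya's inequality over the cells $D^j$, $j\in\mathbb Z$, gives
\be\label{pert}
\|B(w,v)+B(v,w)\|_{V'}\le Cm(t)\|v\|^{1/2}\|v\|_V^{1/2},\qquad v\in V.
\ee
These terms are thus of lower order. For $v_0\in H$, the equation
\be\label{rem}
dv+\big(Av+B(v,v)+B(w,v)+B(v,w)\big)dt=f\,dt+\sigma\,dW,\qquad v(0)=v_0
\ee
has a unique solution with paths in $\X_T$ for all $T$. We call $\mathbf u=U+w+v$ the solution of \eqref{intro1} with initial value $U+w_0+v_0$. By uniqueness for $w$ and for \eqref{rem}, it does not depend on how the initial value is split. This decomposition and the comparison below follow \cite{zhao}, where $\Phi=0$.

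\begin{thm}\label{pipe}
Let $\nu>0$ and $|\Phi|<\nu\,\mathrm{Re}_E$. Let $f,\sigma$ satisfy the hypotheses of Theorem \ref{modes} or Theorem \ref{band}, and let $\mu$ be the invariant measure of \eqref{ns}. There is $c>0$ such that
\be\label{final}
\Big|\E F(\mathbf u(t))-\int_HF(U+v)\,\mu(dv)\Big|\le C_Re^{-ct},\qquad t\ge0,
\ee
whenever $\|w_0\|_{1,b}+\|v_0\|\le R$, $|F|\le1$, and $F$ is $1$-Lipschitz for $\|\cdot\|_{0,b}$. The translate of $\mu$ by $U$ is the only invariant probability measure on $U+V_b+H$, equipped with the Borel $\sigma$-algebra of $L^2_{\rm loc}$.
\end{thm}

\begin{proof}
By It\^o's formula and \eqref{pert},
$$d\|v\|^2+\gamma\|v\|_V^2dt\le(b+c_1m^4\|v\|^2)dt+dM,\qquad d\la M\ra\le4\beta^2\|v\|^2dt.$$
Together with Lemma \ref{decay}, this gives $\E\int_0^t\|v\|_V^2ds\le C_R(1+t)$. The same lemma gives $t_R$ such that, for $t\ge t_R$,
$$\vartheta(s):=\eta\exp\Big(\frac\gamma2(s-t)+c_1\int_s^tm^4\,dr\Big)\le2\eta\quad\mbox{for all } s\in[0,t].$$
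Multiplying the energy inequality by $\vartheta$ and using \eqref{mart} for $v$, we find that $\E\Psi(v(t))\le C_R$ for $t\ge t_R$.

Let $0<\lambda\le1/2$, $t\ge2t_R$ and $s=(1-\lambda)t$. Let $u$ solve \eqref{ns} on $[s,t]$ with the same noise and $u(s)=v(s)$. By exponential mixing and the Markov property,
\be\label{last}
\T(\Law u(t),\mu)\le C_Re^{-c\lambda t}.
\ee
On $[s,t]$, the difference $v-u$ solves \eqref{lin} with $p=v$, $q=u$, $\zeta=0$ and $k=-B(w,v)-B(v,w)$. So \eqref{lin2}, \eqref{pert} and Lemma \ref{decay} give
$$\|v(t)-u(t)\|^2\le C_Re^{-2\kappa_0s}\exp\Big(\frac2\gamma\int_s^t\|u\|_V^2dr\Big)\int_s^t\|v\|_V^2dr.$$
Raise this to the power $\alpha$. The Cauchy-Schwarz inequality and Lemma \ref{moments} yield
$$\E\min\{1,\|v(t)-u(t)\|\}\le\E\|v(t)-u(t)\|^{2\alpha}\le C_R(1+t)^\alpha e^{-\alpha\kappa_0t+\eta b\lambda t/2}.$$
Fix $\lambda$ with $\eta b\lambda\le\alpha\kappa_0$. Since $\|\cdot\|_{0,b}\le\|\cdot\|$, this estimate, \eqref{last} and Lemma \ref{decay} prove \eqref{final}.

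Bounded Lipschitz functions of the restrictions to bounded sets are admissible in \eqref{final}, up to a constant factor, and they determine a measure. Integrating the convergence in \eqref{final} against an invariant measure therefore proves uniqueness.
\end{proof}

Some restriction on the flux is necessary in Theorem \ref{pipe}. The solution $\mathbf u=U+w+v$ is defined for every $\Phi$. Take
$$F(\mathbf u)=\min\Big\{1,\ \limsup_{s\to\infty}\|\mathbf u-U\|_{L^2(D^s)}\Big\}.$$
This function vanishes on $U+H$, and $F(\mathbf u(t))=\min\{1,\|w(t)\|_{0,b}\}$ if $w_0$ is periodic in $x_1$. So \eqref{final}, with any measure $\mu$ on $H$, would force periodic perturbations of Poiseuille flow to decay uniformly on bounded sets. With continuous dependence, this would make the flow stable. For large $|\Phi|/\nu$, however, it has an unstable periodic mode \cite{ggn}, and it is then nonlinearly unstable by the principle of linearized instability \cite{yud}.

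We do not determine the exact range of fluxes for which \eqref{final} holds, nor whether mixing in the weaker local topology persists at large flux. Also, the non-decaying part of our initial data has one uniformly local derivative, whereas \cite{zhao} allows uniformly local $L^2$ data at zero flux.

\begin{thebibliography}{99}

\bibitem{as} A. Agrachev and A. Sarychev, Navier-Stokes equations: controllability by means of low modes forcing, {\it J. Math. Fluid Mech.} 7 (2005), 108-152.

\bibitem{az} P. Anthony and S. Zelik, Infinite-energy solutions for the Navier-Stokes equations in a strip revisited, {\it Commun. Pure Appl. Anal.} 13 (2014), 1361-1393; arXiv:1311.3128.

\bibitem{bkl} J. Bricmont, A. Kupiainen and R. Lefevere, Exponential mixing of the 2D stochastic Navier-Stokes dynamics, {\it Comm. Math. Phys.} 230 (2002), 87-132.

\bibitem{bl} Z. Brze\'zniak and Y. Li, Asymptotic compactness and absorbing sets for 2D stochastic Navier-Stokes equations on some unbounded domains, {\it Trans. Amer. Math. Soc.} 358 (2006), 5587-5629.

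\bibitem{bks} O. Butkovsky, A. Kulik and M. Scheutzow, Generalized couplings and ergodic rates for SPDEs and other Markov models, {\it Ann. Appl. Probab.} 30 (2020), 1-39.

\bibitem{ems} W. E, J. Mattingly and Ya. Sinai, Gibbsian dynamics and ergodicity for the stochastically forced Navier-Stokes equation, {\it Comm. Math. Phys.} 224 (2001), 83-106.

\bibitem{fm} F. Flandoli and B. Maslowski, Ergodicity of the 2-D Navier-Stokes equation under random perturbations, {\it Comm. Math. Phys.} 172 (1995), 119-141.

\bibitem{ggn} E. Grenier, Y. Guo and T. Nguyen, Spectral instability of general symmetric shear flows in a two-dimensional channel, {\it Adv. Math.} 292 (2016), 52-110.

\bibitem{hm06} M. Hairer and J. Mattingly, Ergodicity of the 2D Navier-Stokes equations with degenerate stochastic forcing, {\it Ann. of Math.} 164 (2006), 993-1032.

\bibitem{hm08} M. Hairer and J. Mattingly, Spectral gaps in Wasserstein distances and the 2D stochastic Navier-Stokes equations, {\it Ann. Probab.} 36 (2008), 2050-2091.

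\bibitem{hms} M. Hairer, J. Mattingly and M. Scheutzow, Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations, {\it Probab. Theory Related Fields} 149 (2011), 223-259.

\bibitem{kns} S. Kuksin, V. Nersesyan and A. Shirikyan, Exponential mixing for a class of dissipative PDEs with bounded degenerate noise, {\it Geom. Funct. Anal.} 30 (2020), 126-187.

\bibitem{ks12} S. Kuksin and A. Shirikyan, {\it Mathematics of Two-Dimensional Turbulence}, Cambridge University Press, 2012.

\bibitem{ks17} S. Kuksin and A. Shirikyan, Rigorous results in space-periodic two-dimensional turbulence, {\it Phys. Fluids} 29 (2017), 125106; arXiv:1712.09830.

\bibitem{lwxzz} Z. Liu, D. Wei, S. Xiang, Z. Zhang and J.-C. Zhao, Exponential mixing for random nonlinear wave equations: weak dissipation and localized control, arXiv:2407.15058.

\bibitem{mp} J. Mattingly and \'E. Pardoux, Malliavin calculus for the stochastic 2D Navier-Stokes equation, {\it Comm. Pure Appl. Math.} 59 (2006), 1742-1790.

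\bibitem{ner} V. Nersesyan, Ergodicity for the randomly forced Navier-Stokes system in a two-dimensional unbounded domain, {\it Ann. Henri Poincar\'e} 23 (2022), 2277-2294.

\bibitem{nz1} V. Nersesyan and M. Zhao, Exponential mixing for the white-forced complex Ginzburg-Landau equation in the whole space, arXiv:2308.04918.

\bibitem{nz2} V. Nersesyan and M. Zhao, Polynomial mixing for the white-forced Navier-Stokes system in the whole space, arXiv:2410.15727.

\bibitem{ros} R. Rosa, The global attractor for the 2D Navier-Stokes flow on some unbounded domains, {\it Nonlinear Anal.} 32 (1998), 71-85.

\bibitem{shi} A. Shirikyan, Control and mixing for 2D Navier-Stokes equations with space-time localised noise, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015), 253-280.

\bibitem{vil} C. Villani, {\it Optimal Transport: Old and New}, Springer, 2009.

\bibitem{wan99} B. Wang, Attractors for reaction-diffusion equations in unbounded domains, {\it Physica D} 128 (1999), 41-52.

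\bibitem{wan09} B. Wang, Upper semicontinuity of random attractors for non-compact random dynamical systems, arXiv preprint, June 2009.

\bibitem{yud} V. I. Yudovich, {\it The Linearization Method in Hydrodynamical Stability Theory}, American Mathematical Society, 1989.

\bibitem{zhao} M. Zhao, Polynomial mixing for infinite-energy solutions of the white-forced Navier-Stokes equation in an infinite pipe, arXiv:2610.15216.

\end{thebibliography}

\end{document}
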